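\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Aa}{\mathbb A}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Vv}{\mathbb V}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\length}{length}

\title[Uniform divisibility of twisted Alexander polynomials]
{A uniform divisibility theorem for\\ twisted Alexander polynomials of plane curves}
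\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Alexander polynomial $\Delta$ of a plane curve of degree $d$, twisted by an arbitrary complex representation. Away from the roots determined by the meridians, we show that $\Delta^{d^2}$ divides $\prod_P\Delta_P^{24\mu_P}$, where $\Delta_P$ and $\mu_P$ are the local polynomials and Milnor numbers. We also show that $\Delta$ divides the fifteenth power of the least common multiple of the $\Delta_P$. Thus the divisibility theorem of Cogolludo and Florens needs no unitarity, and its product can be replaced by a bound which grows neither with the degree nor with the number of singular points. As an application, the classical Alexander polynomial of an irreducible curve with nodes and cusps has degree at most $24$.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Zariski on cuspidal sextics, it has been known that the singularities of a plane curve restrict the fundamental group of its complement, but do not determine it. The basic restriction of this kind is due to Libgober~\cite{Li1}: the Alexander polynomial divides both the product of the local polynomials and the polynomial of the link at infinity. Degtyarev~\cite{De} showed that some of the local factors can be discarded.

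Cogolludo and Florens~\cite{CF} brought the twisted polynomials of knot theory into the subject. For a unitary representation whose link modules are torsion, they proved that
\begin{equation}\label{eq-CF}
\alpha\cdot\Delta_\infty\cdot\prod_{P\in\Sing\cC}\Delta_P=\Delta\cdot\overline{\Delta}\cdot\det\varphi .
\end{equation}
Here $\Delta$, $\Delta_P$ and $\Delta_\infty$ are the polynomials of the affine curve $\cC$, of its singularity links and of its link at infinity. The factor $\alpha$ comes from the meridians, and $\varphi$ is the twisted intersection form. Liu and Maxim~\cite{LM} extended the untwisted formula to hypersurfaces. Further torsion and divisibility results in the twisted case are due to Libgober~\cite{Li2}, Maxim and Wong~\cite{MW}, and Elduque~\cite{El}.

All these results bound the multiplicity of a root of $\Delta$ by a quantity which grows with the degree $d$ or with the number of singular points. To our knowledge, it has remained open whether such growth really occurs, even for the classical polynomial $(t^2-t+1)^m$ of an irreducible curve with nodes and cusps. Cogolludo and Libgober~\cite{CL} discuss this problem, prove $m\le\frac56d-1$, and give an example with $m=4$. Kloosterman~\cite{Kl} lowered the bound to about $0.45\,d$.

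In this paper we show that the multiplicity of a global root is at most fifteen times a weighted average of the local multiplicities. This holds for every curve and every complex representation.

Let $\cC=\cC_1\cup\dots\cup\cC_r\subset\Cc^2$ be a reduced curve of degree $d$, let $U=\Cc^2\setminus\cC$, and let $\gamma_\ell$ be a meridian of $\cC_\ell$. As in~\cite{CF}, fix an epimorphism $\eps:\pi_1(U)\to\Zz$ with $q_\ell=\eps(\gamma_\ell)\ne0$ for all $\ell$. Let $\rho:\pi_1(U)\to\GL(V)$ be a complex representation of dimension $n$. We put
$$\alpha_\ell=\det(\Id-t^{q_\ell}\rho(\gamma_\ell)),\qquad \Lambda=\Cc[t^{\pm1}],\qquad \Lambda'=\Lambda[(\alpha_1\cdots\alpha_r)^{-1}].$$
The closure $\bar\cC\subset\Pp^2$ may meet the line at infinity $\cL_\infty$ in any way. Let $\Sigma$ be the singular set of $\bar\cC\cup\cL_\infty$. For $P\in\Sigma$, let $\mu_P$ be the Milnor number of $\bar\cC\cup\cL_\infty$ at $P$, and let $\Delta_P$ be the twisted polynomial of its link. At a node, and in particular at a transversal point at infinity, $\Delta_P$ is a unit of $\Lambda'$.

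\begin{thm}\label{thm-main}
There are integers $w_P$, $P\in\Sigma$, depending only on the curve, with
$$0\le w_P\le\min\{d^2,\,24\mu_P\}\qquad\text{and}\qquad\sum_{P\in\Sigma}w_P\le15\,d^2,$$
such that, for every $(\eps,\rho)$,
$$\Delta^{d^2}\ \text{ divides }\ \prod_{P\in\Sigma}\Delta_P^{\,w_P}\ \text{ in }\Lambda'.$$
In particular, $\Delta$ divides both $\prod_P\Delta_P$ and $\big(\lcm_P\Delta_P\big)^{15}$ in $\Lambda'$.
\end{thm}

Theorem~\ref{thm-main} is derived from a sharp inequality. Let $e_P$ be the sum of the squares of the multiplicities of the strict transforms of $\bar\cC$ at the points blown up over $P$ in the embedded resolution of \S\ref{sec-res}. For affine points, $e_P=6$ at a cusp and $e_P=\nu^2$ at an ordinary $\nu$-fold point.

\begin{thm}\label{thm-sharp}
Suppose that $\rho$ is irreducible and that $\xi\in\Cc^*$ is not a root of $\alpha_1\cdots\alpha_r$. If $m$ and $m_P$ are the multiplicities of $\xi$ as a root of $\Delta$ and of $\Delta_P$, then
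$$d^2\,\frac{m}{m+n}\ \le\ \sum_{P\in\Sigma}e_P\,\frac{m_P}{m_P+n}.$$
For every $n$, equality occurs with $m>0$ for curves of arbitrarily large degree.
\end{thm}

In the classical case, where $\cL_\infty$ is generic, $\rho$ is trivial and all $q_\ell=1$, one obtains the following bounds.

\begin{cor}\label{cor-classical}
Let $\Delta_\cC$ be the classical Alexander polynomial of a reduced projective plane curve of degree $d$.
\begin{enumerate}
\item If all points of the curve have multiplicity at most $\nu$, then every root $\xi\neq1$ of $\Delta_\cC$ has multiplicity at most $15(\nu-1)$.
\item If the singularities are nodes and $\kappa$ ordinary cusps, then the exponent $m$ of $t^2-t+1$ in $\Delta_\cC$ satisfies
$$\kappa\ge\frac{d^2}{3}\cdot\frac{m}{m+1}\qquad\text{and}\qquad m\le12.$$
\end{enumerate}
\end{cor}

Formula~\eqref{eq-CF} itself also holds without unitarity, once $\overline\Delta$ is replaced by the polynomial of the dual representation (Proposition~\ref{prop-CF}). That is a routine adaptation of~\cite{CF}, whereas the theorems above need a different method. We regard a quotient of the Alexander module as an extension of local systems and give it a stable filtered structure. Theorem~\ref{thm-sharp} then follows from Mochizuki's Bogomolov--Gieseker inequality~\cite{Mo}. The weights $w_P$ are controlled by Langer's orbifold Bogomolov--Miyaoka--Yau inequality~\cite{La}.

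Several ingredients have precedents. The comparison of $d^2$ with a sum of squares of multiplicities goes back to Nori~\cite{No}, and Theorem~\ref{thm-sharp} may be seen as a linear analogue of the index bound in his weak Lefschetz theorem. Parabolic Bogomolov--Gieseker inequalities were applied to arrangements by de Borbon and Panov~\cite{BP}. Our choice of orbifold structure follows the use of double planes by Hirzebruch and Ivinskis to bound the number of cusps; see~\cite{Hi}. For line arrangements, Xie, Yu and Zheng~\cite{XYZ} recently used Hirzebruch's inequality to show that the roots of $\Delta_\cC$ have order at most five, unless the lines are concurrent.

Section~\ref{sec-tw} fixes conventions and constructs the extensions. Section~\ref{sec-ineq} states the inequalities of Mochizuki and Langer, and Section~\ref{sec-links} deals with the local homology. The theorems are proved in Section~\ref{sec-curves}. Section~\ref{sec-ex} contains the proof of Corollary~\ref{cor-classical}, the cases of equality, and an application to line arrangements.

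Two limitations should be noted. First, the $\alpha_\ell$ have to be inverted: for $d$ generic lines in the classical case, $\Delta=(t-1)^{d-2}$ while every $\Delta_P=1$. Second, we do not determine the best exponent of the least common multiple in Theorem~\ref{thm-main}. It lies between $4$ and $15$.

\section{Twisted Alexander polynomials}\label{sec-tw}

\subsection{Orders and multiplicities}

Let $\Vv_\Lambda=\Lambda\otimes V$ be the local system on $U$ with monodromy $g\mapsto t^{\eps(g)}\rho(g)$. For $Y\subset U$ of the homotopy type of a finite complex, let $\Delta^i(Y)$ be the order of $H_i(Y;\Vv_\Lambda)$, and put $\Delta(Y)=\Delta^1(Y)/\Delta^0(Y)$. Then $\Delta=\Delta(U)$ and $\Delta_P=\Delta(U_P)$, where $U_P$ is the intersection of $U$ with a small ball around $P$. Orders are defined up to units. They commute with field extensions, so Theorem~\ref{thm-main} also covers the subfields of $\Cc$ allowed in~\cite{CF}.

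We give order $0$ to a module which is not torsion. Its roots then have multiplicity $\infty$, and $\frac{\infty}{\infty+n}$ is read as $1$. With this convention, Theorems~\ref{thm-main} and~\ref{thm-sharp} need no torsion hypothesis. The former implies that the global module is torsion whenever the local ones are.

Call $Y$ \emph{admissible} if it is connected and contains a meridian of some $\cC_\ell$. In that case $\Delta^0(Y)$ divides $\alpha_\ell$, so $\Delta(Y)\in\Lambda'$. The sets $U$ and $U_P$ are admissible.

From now on, fix $\xi\in\Cc^*$ which is not a root of $\alpha_1\cdots\alpha_r$. Let $R$ be the localization of $\Lambda$ at $(t-\xi)$, and put $\Vv=R\otimes_\Lambda\Vv_\Lambda$ and $V_\xi=\Vv/(t-\xi)\Vv$. No meridian of $\cC$ has the eigenvalue $1$ on $V_\xi$. For admissible $Y$ one has $H_0(Y;\Vv)=0$, and hence
\begin{equation}\label{eq-fibre}
H_1(Y;\Vv)/(t-\xi)H_1(Y;\Vv)\cong H_1(Y;V_\xi).
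\end{equation}
We write $M=H_1(U;\Vv)$ and $M_P=H_1(U_P;\Vv)$. Their lengths are the multiplicities $m$ and $m_P$.

\subsection{Extensions of local systems}

An $R$-module $A$ of finite length defines a complex local system $\underline A$ on $U$, with monodromy $g\mapsto t^{-\eps(g)}$. Since $\eps$ is onto, the subsystems of $\underline A$ correspond to the submodules of $A$. We also write $V$ for the local system given by $\rho$. If $A$ is a quotient of $M$, let $A_Y$ be the image of $H_1(Y;\Vv)$ in $A$.

\begin{lemma}\label{lem-ext}
Let $A$ be a quotient of $M$ of finite length. There is an exact sequence of local systems on $U$
$$0\longrightarrow\underline A\longrightarrow W\longrightarrow V\longrightarrow0$$
such that, for every admissible $Y$ and every submodule $A'\subset A$:
\begin{enumerate}
\item the map $W/\underline{A'}\to V$ has a section over $Y$ if and only if $A_Y\subset A'$;
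\item every morphism $V\to\underline{A/A'}$ over $Y$ is zero.
\end{enumerate}
If $\rho$ is irreducible, every proper subsystem of $W$ on $U$ is contained in $\underline A$.
\end{lemma}

\begin{proof}
The local systems $\Hom_R(\Vv,A)$ and $\Hom_\Cc(V,\underline A)$ coincide. Since $H_0(Y;\Vv)=0$, the universal coefficient theorem gives
$$\Ext^1_Y(V,\underline A)=H^1(Y;\Hom_R(\Vv,A))\cong\Hom_R(H_1(Y;\Vv),A),$$
naturally in $Y$ and $A$. Let $W$ correspond to the quotient map $M\to A$. Then (1) follows from naturality. The only eigenvalue of $\gamma_\ell$ on $\underline A$ is $\xi^{-q_\ell}$, which is not an eigenvalue of $\rho(\gamma_\ell)$. This gives (2).

Suppose that $\rho$ is irreducible and that $W'\subset W$ is not contained in $\underline A$. Then $W'$ maps onto $V$. Write $W'\cap\underline A=\underline{A'}$. The subsystem $W'/\underline{A'}$ provides a section of $W/\underline{A'}\to V$ over $U$. By (1), $A'\supset A_U=A$, so $W'=W$.
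\end{proof}

\section{Two inequalities on surfaces}\label{sec-ineq}

\subsection{Filtered local systems}

Let $S$ be a smooth projective surface, $D$ a simple normal crossing divisor, and $W$ a complex local system on $S\setminus D$. Suppose that finitely many pairs $(W_j,Z_j)$ are given. Here $Z_j$ is an effective $\Qq$-divisor with support $|Z_j|\subset D$, and $W_j$ is a subsystem of $W$ of constant rank, defined on a neighborhood of $|Z_j|$ minus $D$. Assume that near each point of $|Z_j|\cap|Z_k|$, one of $W_j$, $W_k$ contains the other. For a subsystem $W'\subset W$ on $S\setminus D$, put
$$c_1(W')=\sum_j\rk(W'\cap W_j)\,Z_j .$$

\begin{thm}[{\cite[Corollary 6.8]{Mo}}]\label{thm-BG}
Suppose that, for some ample divisor $L$, every subsystem $0\ne W'\subsetneq W$ satisfies $c_1(W')\cdot L/\rk W'<c_1(W)\cdot L/\rk W$. Then
$$\sum_{j,k}\min\{\rk W_j,\rk W_k\}\;Z_j\cdot Z_k\ \le\ \frac{c_1(W)^2}{\rk W}.$$
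\end{thm}

The translation into the language of~\cite[\S6]{Mo} is as follows. Along a component $Z$ of $D$, the $W_j$ with $Z\subset|Z_j|$ form a flag in $W$. Index each step of this flag by minus the coefficient of $Z$ in $\sum Z_j$, the sum being over those $j$ for which $W_j$ contains that step. This defines a filtered local system. Its first parabolic Chern class is $c_1(W)$, the hypothesis is $\mu_L$-stability, and the left-hand side is twice its second parabolic Chern character.

\subsection{Orbifold Euler numbers}

Let $S$ be a normal projective surface and $\Gamma$ a $\Qq$-divisor with coefficients in $[0,1]$. The number $e_{\rm orb}(S,\Gamma)$ is the Euler characteristic of $S$, with each point weighted by its local orbifold Euler number.

\begin{thm}[{\cite[Theorem 0.1]{La}}]\label{thm-BMY}
If $(S,\Gamma)$ is log canonical and a multiple of $K_S+\Gamma$ is effective, then $(K_S+\Gamma)^2\le3\,e_{\rm orb}(S,\Gamma)$.
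\end{thm}

We need the local numbers of the following germs, all of which are log canonical; see~\cite[\S\S3, 8, 9, 11]{La}.
\begin{itemize}
\item For $(\Cc^2,a\{x=0\}+b\{y=0\})$ the number is $(1-a)(1-b)$. For the quotient of this pair by $\pm1$ it is half of that.
\item For $(\Cc^2,\frac12C)$, with $C$ of type $\Aa_k$, it is $\frac1{2(k+1)}$. This pair is the quotient of $\Cc^2$ by the dihedral reflection group of order $2(k+1)$.
\item For $(\Cc^2,aC)$, with $C$ an ordinary cusp and $\frac16\le a\le\frac56$, it is $\frac32(\frac56-a)^2$. This value is used only for the number $12$ in Corollary~\ref{cor-classical}.
\end{itemize}

\section{Links of singularities}\label{sec-links}

\subsection{A bound for the local homology}

\begin{lemma}\label{lem-local}
Let $G$ be the local fundamental group of a reduced plane curve germ $Z$ of multiplicity $k$. Let $N$ be an $n$-dimensional representation of $G$ on which the meridians of some branch $Z_0$ do not have the eigenvalue $1$. Then $\dim H_1(G;N)\le n(k-1)$. If $Z$ has at least two distinct tangents, then $\dim H_1(G;N)\le n(k-2)$.
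\end{lemma}

\begin{proof}
After replacing $N$ by its dual, it suffices to bound $H^1(G;N)$. Since $N^G=0$, the coboundaries form a space of dimension $n$. Choose coordinates such that $x=0$ is not tangent to $Z$. Then $G$ is generated by $k$ meridians lying in a line $x=\eta$, with $\eta>0$ small. Hence the cocycles form a space of dimension at most $nk$, which gives the first bound.

Suppose that there are several tangents. Take $b>0$ larger than the absolute values of their slopes. Choose a closed topological disc $\Omega\subset\{|s|\le b\}$, with $b\in\partial\Omega$, which contains the slope of $Z_0$ in its interior and no other slope. For small $\eta$, the solid torus $T=\{(x,sx):|x|=\eta,\ s\in\Omega\}$ meets $Z$ in a closed braid with $j<k$ strands.

Take $(\eta,b\eta)$ as base point. Choose the meridians $g_1,\dots,g_k$ so that $g_1,\dots,g_j$ generate the group of the fiber of $T\setminus Z$ over $x=\eta$, and so that $g_1\cdots g_k$ is the loop $(\eta,e^{i\theta}b\eta)$. The loop $z=(e^{i\theta}\eta,e^{i\theta}b\eta)$ is a section of the fibration $T\setminus Z\to\{|x|=\eta\}$, so it normalizes $\langle g_1,\dots,g_j\rangle$. Moreover $z=g_1\cdots g_k$, because the loop $(e^{i\theta}\eta,b\eta)$ bounds a disc disjoint from $Z$.

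Let $c$ be a cocycle vanishing on $g_1,\dots,g_{k-1}$. In the affine action of $G$ on $N$ defined by $c$, these elements fix $0$. Some $g\in\{g_1,\dots,g_j\}$ is a meridian of $Z_0$, and $0$ is its only fixed point. Since $z^{-1}gz$ fixes $0$, it follows that $z$ fixes $0$. Then $g_k$ fixes $0$ too, and $c=0$. So the cocycles form a space of dimension at most $n(k-1)$.
\end{proof}

In particular, by~\eqref{eq-fibre} and Nakayama's lemma, $M_P=0$ at every node of $\bar\cC\cup\cL_\infty$.

\subsection{Infinitely near points}\label{sec-res}

We resolve $\bar\cC\cup\cL_\infty$ as follows. At each stage, let $C$ be the strict transform of $\bar\cC$. Let $B$ be the union of the exceptional curves and the strict transform of $\cL_\infty$; it has simple normal crossings. We blow up a point $Q\in C$ whenever $C$ is singular at $Q$ or $(C\cdot B)_Q\ge2$. The process ends with a surface $S$ on which the strict transform $\tilde C$ is smooth and transversal to $B$.

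The points blown up are called \emph{centers}. We write $Q'\ge Q$ if $Q'$ is equal or infinitely near to $Q$. For a center $Q$, let $\nu_Q\geq1$ and $b_Q\in\{0,1,2\}$ be the multiplicities of $C$ and $B$ at $Q$. Thus $b_Q=0$ exactly when $Q\in\Sing\cC$. We put $e_P=\sum_{Q\ge P}\nu_Q^2$.

Let $h$ be the pull-back to $S$ of the class of a line, and $E_Q$ the total transform of the exceptional curve of $Q$. These classes are pairwise orthogonal, and
\begin{equation}\label{eq-classes}
h^2=1,\qquad E_Q^2=-1,\qquad\tilde C=dh-\sum_Q\nu_QE_Q .
\end{equation}
Let $U_Q\subset U$ be the complement of $C\cup B$ in a small ball around $Q$. The balls are chosen so that $U_{Q'}\subset U_Q$ for $Q'\ge Q$. Each $U_Q$ is admissible, and is the intersection of $U$ with a neighborhood of $|E_Q|$ in $S$.

Call $Q$ \emph{tangential} if $C\cup B$ has a single tangent line at $Q$. If $Q$ lies over an affine point of type $\Aa_k$ with $k\ge2$, put $y_Q=2$. For all other centers, put
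$$y_Q=\begin{cases}\nu_Q+b_Q&\text{if $Q$ is tangential,}\\ \nu_Q+b_Q-1&\text{otherwise.}\end{cases}$$
For a quotient $A$ of $M$ of finite length, write $A_Q=A_{U_Q}$, $a=\dim_\Cc A$ and $a_Q=\dim_\Cc A_Q$. We use the same notation for $P\in\Sigma$. Note that $A_{Q'}\subset A_Q$ for $Q'\ge Q$.

\begin{cor}\label{cor-y}
If $(t-\xi)A=0$, then $a_Q+n\le n\,y_Q$ for every center $Q$.
\end{cor}

\begin{proof}
By~\eqref{eq-fibre}, $A_Q$ is a quotient of $H_1(U_Q;V_\xi)$, so Lemma~\ref{lem-local} applies to the germ of $C\cup B$ at $Q$. If $Q$ lies over an affine double point $P$, it gives $a_Q\le a_P\le n$.
\end{proof}

\section{Plane curves}\label{sec-curves}

Throughout this section, $f(x)=x/(x+n)$. This function is increasing and concave for $x\ge0$, and $f(0)=0$.

\subsection{The sharp inequality}

\begin{prop}\label{prop-key}
If $\rho$ is irreducible, every quotient $A$ of $M$ of finite length satisfies
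$$d^2f(a)\le\sum_Q\nu_Q^2\,f(a_Q),$$
where $Q$ runs over all centers.
\end{prop}

\begin{proof}
Let $W$ be given by Lemma~\ref{lem-ext}; it has rank $n+a$. We construct on $S$ the data required in Theorem~\ref{thm-BG}.

Near a point of $\tilde C$, the local fundamental group of $U$ is abelian and contains a well-defined meridian $\gamma_\ell$ of $\tilde C$. Let $V'\subset W$ be the sum of the generalized eigenspaces of $\gamma_\ell$ for the eigenvalues other than $\xi^{-q_\ell}$. These subspaces glue to a subsystem along $\tilde C$, and $W=\underline A\oplus V'$ there. In particular, $\rk V'=n$.

For each center $Q$, Lemma~\ref{lem-ext}(1) gives a section of $W/\underline{A_Q}\to V$ over $U_Q$. Let $W_Q\subset W|_{U_Q}$ be the preimage of its image. Then $W_Q$ is an extension of $V$ by $\underline{A_Q}$, of rank $n_Q=n+a_Q$, and $W/W_Q\cong\underline{A/A_Q}$.

These subsystems are nested. If $Q'\ge Q$, the map $W_{Q'}\to W/W_Q$ over $U_{Q'}$ kills $\underline{A_{Q'}}$. It therefore factors through $V$, and vanishes by Lemma~\ref{lem-ext}(2). So $W_{Q'}\subset W_Q$. For the same reason, $V'\subset W_Q$ near $\tilde C\cap|E_Q|$. If $Q$ and $Q'$ are not comparable, then $|E_Q|$ and $|E_{Q'}|$ are disjoint.

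We may thus use the pairs
$$(V',\tilde C)\qquad\text{and}\qquad(W_Q,\,c_QE_Q),\quad\text{where } c_Q=\frac{n\,\nu_Q}{n_Q}.$$
By~\eqref{eq-classes},
$$c_1(W)=n\tilde C+\sum_Qn\,\nu_QE_Q=nd\,h .$$
Let $0\neq W'\subsetneq W$. By Lemma~\ref{lem-ext}, $W'\subset\underline A$, so $W'\cap V'=0$. Hence $c_1(W')\cdot h=0$, while $c_1(W)\cdot h=nd>0$. The class $c_1(W')$ takes only finitely many values. So the hypothesis of Theorem~\ref{thm-BG} holds for $L=L_0+kh$, with $L_0$ ample and $k$ large.

By~\eqref{eq-classes} again, the left-hand side in Theorem~\ref{thm-BG} equals
\begin{align*}
n\tilde C^2+2n\sum_Qc_Q\nu_Q-\sum_Qn_Qc_Q^2
&=nd^2-n\sum_Q\nu_Q^2+\sum_Q\frac{n^2\nu_Q^2}{n_Q}\\
&=nd^2-n\sum_Q\nu_Q^2f(a_Q).
\end{align*}
The right-hand side equals $n^2d^2/(n+a)=nd^2-nd^2f(a)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Apply Proposition~\ref{prop-key} to $A=M/(t-\xi)^kM$. One has $a_Q\le m_P$ for $Q\ge P$, and $a\to m$ as $k\to\infty$. The cases of equality are given in~\S\ref{sec-pencils}.
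\end{proof}

\subsection{The weights}

For each center, put $v_Q=\nu_Q^2\,(15-14/y_Q)>0$.

\begin{prop}\label{prop-weights}
There are integers $\bar w_P$, $P\in\Sigma$, depending only on the curve, such that
$$\sum_{Q\ge P}v_Q\ \le\ \bar w_P\ \le\ 24\mu_P\qquad\text{and}\qquad\sum_P\bar w_P\le15\,d^2 .$$
\end{prop}

\begin{proof}
If $P$ is an affine point of type $\Aa_k$, put $\bar w_P=\sum_{Q\ge P}v_Q$. Since $e_P=2(k+1)$, this is $4$ for $k=1$ and $16(k+1)$ for $k\ge2$. In both cases
\begin{equation}\label{eq-Ak}
\bar w_P\le24k\qquad\text{and}\qquad\bar w_P\le18\Big(k+1-\frac1{k+1}\Big).
\end{equation}
For every other $P$, put $\bar w_P=\sum_{Q\ge P}u_Q$, where, with $\nu=\nu_Q$,
$$u_Q=\begin{cases}
15\nu^2-12\nu-12&\text{if }b_Q=0,\\
15\nu^2-6\nu-12&\text{if }b_Q=1,\ \nu\ge2,\\
3&\text{if }b_Q=1,\ \nu=1,\\
15\nu^2&\text{if }b_Q=2.
\end{cases}$$
In the rest of the proof we consider only centers over these other points. Thus $b_Q=0$ implies $\nu_Q\ge3$.

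A center with $b_Q=2$ is never tangential, and a center with $b_Q=\nu_Q=1$ always is. If $Q$ is tangential and $b_Q=1$, there is exactly one center $Q^+$ in the first neighborhood of $Q$, and $b_{Q^+}=2$. The map $Q\mapsto Q^+$ is injective.

\smallskip
\emph{Step 1: the lower bound.} Put $\sigma_Q=u_Q-v_Q$. We must show that $\sum_{Q\ge P}\sigma_Q\ge0$. For centers which are not tangential,
$$\sigma_Q=\begin{cases}
14\nu^2/(\nu-1)-12\nu-12>0&\text{if }b_Q=0,\\
8\nu-12>0&\text{if }b_Q=1,\\
14\nu^2/(\nu+1)\ge7&\text{if }b_Q=2.
\end{cases}$$
For tangential centers, $\sigma_Q\ge-6$. Indeed, $\sigma_Q=2\nu-12$ if $b_Q=0$. If $b_Q=1$, then $\sigma_Q=-5$ for $\nu=1$, $\sigma_Q=-16/3$ for $\nu=2$, and $\sigma_Q>8\nu-26$ for $\nu\ge3$.

So each tangential center $Q$ with $b_Q=1$ is compensated by $Q^+$. It remains to find a further surplus of $6$ when $P$ itself is affine and tangential. In that case the strict transform meets the first exceptional curve at a single point $Q_1$. There $b_{Q_1}=1$ and $(C\cdot B)_{Q_1}=\nu_P\ge3$, so $Q_1$ is a center.

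Suppose that $Q_1$ is not tangential. If $\nu_{Q_1}=\nu_P$, then $\sigma_{Q_1}\ge12$. Otherwise, a branch of $C$ is tangent to $B$ at $Q_1$. The first neighborhood of $Q_1$ then contains a center with $b=2$, which is not of the form $Q^+$.

Suppose that $Q_1$ is tangential, and let $Q_2=Q_1^+$. If $\nu_{Q_2}\ge2$, then $\sigma_{Q_2}>12$ compensates both $P$ and $Q_1$. Otherwise $C$ is smooth at $Q_2$, and it is tangent to a branch of $B$ because $(C\cdot B)_{Q_2}=\nu_P\ge3$. The next center then has $b=2$ and is not of the form $Q^+$. This gives the required surplus in all cases.

\smallskip
\emph{Step 2: the upper bound.} Let $\mu$, $\beta$ and $i$ be the Milnor number of $\bar\cC$ at $P$, its number of branches, and $(\bar\cC\cdot\cL_\infty)_P$. Milnor's formula gives $\sum_{Q\geq P}\nu_Q(\nu_Q-1)=\mu+\beta-1$. Each blow-up lowers $C\cdot B$ by $\nu_Q(b_Q-1)$, so $\sum_{Q\geq P}\nu_Q(b_Q-1)=i-\beta$. Therefore
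$$\sum_{Q\ge P}\nu_Q(\nu_Q+b_Q-2)=\mu+i-1 .$$
One has $\mu_P=\mu$ if $P$ is affine, and $\mu_P=\mu+2i-1$ otherwise. In both cases $\mu_P\ge\sum_{Q\ge P}\mu'_Q$, where $\mu'_Q$ is $(\nu-1)^2$, $\nu(\nu-1)$ or $\nu^2$ according as $b_Q=0$, $1$ or $2$. In the four cases defining $u_Q$, the difference $24\mu'_Q-u_Q$ equals
$$9(\nu-2)^2,\qquad9(\nu-1)^2+3,\qquad-3,\qquad9\nu^2 .$$
Each term $-3$ is compensated by the corresponding $Q^+$. Hence $\bar w_P\le24\mu_P$.

\smallskip
\emph{Step 3: the sum.} Add two general lines to $B$. Then $K+B\sim0$ and $\chi(\Pp^2\setminus B)=0$. Perform only the blow-ups which do not lie over affine double points. On each surface $S'$ obtained in this way, consider
$$\Theta=36\,\chi(S'\setminus B)-12(K+B)^2+6\,C\cdot(K+B)+15\,C^2 .$$
On $\Pp^2$ one has $\Theta=15d^2$. A blow-up with exceptional curve $E$ adds $(2-b_Q)E$ to the pull-back of $K+B$, and subtracts $\nu_QE$ from that of $C$. It lowers $\chi(S'\setminus B)$ by $1$ if $b_Q=0$, and preserves it otherwise. So the class $K+B$ remains effective, and $\Theta$ drops by $u_Q$, except that it drops by $u_Q-6$ if $b_Q=\nu_Q=1$. Let $p$ be the number of centers of this last kind. On the final surface $S'$,
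$$\Theta=15d^2-\sum_Qu_Q+6p .$$

Put $\Gamma=B+\frac12C$ on $S'$. The curve $C$ is transversal to $B$, and its only singularities are the affine points of type $\Aa_k$. Summing over these points, one has $\chi(C\setminus B)=-C\cdot(K+B+C)+\sum k$ and
$$e_{\rm orb}(S',\Gamma)=\chi(S'\setminus B)-\frac12\chi(C\setminus B)-\sum\Big(\frac12-\frac1{2(k+1)}\Big).$$
It follows that
$$12\big(3e_{\rm orb}(S',\Gamma)-(K+\Gamma)^2\big)=\Theta-18\sum\Big(k+1-\frac1{k+1}\Big).$$

If $b_Q=\nu_Q=1$, the exceptional curve of $Q$ becomes a $(-2)$-curve $E$ on $S'$. It is disjoint from $C$ and meets the rest of $B$ at a single point, on the exceptional curve of $Q^+$. In particular $(K+\Gamma)\cdot E=-1$. Contract these $p$ disjoint curves. Each new germ is the quotient of $(\Cc^2,\{x=0\})$ by $\pm1$. So the pair remains log canonical, and $e_{\rm orb}$ does not change. The class $K+\Gamma$ remains $\Qq$-effective, and its square increases by $p/2$. Theorem~\ref{thm-BMY}, applied to the contracted pair, gives
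$$0\le15d^2-\sum_Qu_Q-18\sum\Big(k+1-\frac1{k+1}\Big).$$
By~\eqref{eq-Ak}, this implies $\sum_P\bar w_P\le15d^2$.
\end{proof}

\subsection{Relation with local polynomials}

\begin{prop}\label{prop-linear}
Suppose that $\rho$ is irreducible. Every quotient $A$ of $M$ with $(t-\xi)A=0$ satisfies $d^2a\le\sum_P\bar w_P\,a_P$.
\end{prop}

\begin{proof}
For $Q\ge P$, Corollary~\ref{cor-y} and the inequality $a_Q\le a_P$ give
$$f(a_Q)=\Big(15-\frac{14n}{a_Q+n}\Big)\frac{f(15a_Q)}{15}\le\Big(15-\frac{14}{y_Q}\Big)\frac{f(15a_P)}{15}.$$
By Propositions~\ref{prop-key} and~\ref{prop-weights},
$$f(a)\le\sum_P\frac{\bar w_P}{15d^2}\,f(15a_P)\le f\Big(\frac1{d^2}\sum_P\bar w_P\,a_P\Big).$$
The last step holds because $f$ is concave, $f(0)=0$, and the coefficients add up to at most $1$. Since $f$ is strictly increasing, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $w_P=\min\{d^2,\bar w_P\}$. We have to show that
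\begin{equation}\label{eq-goal}
d^2m\le\sum_Pw_P\,m_P
\end{equation}
for every $\xi$ as in Section~\ref{sec-tw}. The weight $w_P$ vanishes only at transversal points at infinity, where $m_P=0$. So we may assume that all $m_P$ are finite.

Suppose first that $\rho$ is irreducible. Let $\Sigma'$ be the set of points with $\bar w_P>d^2$, and let $M'$ be the quotient of $M$ by the images of the $M_P$ with $P\in\Sigma'$. For a finitely generated $R$-module $N$, write $\gr^kN=(t-\xi)^kN/(t-\xi)^{k+1}N$, so that $\length N=\sum_{k\ge0}\dim\gr^kN$.

Multiplication by $(t-\xi)^k$ makes $A=\gr^kM'$ a quotient of $M$ killed by $t-\xi$. For this quotient, $A_P$ is the image of $\gr^kM_P$, and it is zero if $P\in\Sigma'$. Apply Proposition~\ref{prop-linear} and sum over $k$. One obtains
$$d^2\length M'\le\sum_{P\notin\Sigma'}\bar w_P\,m_P .$$
Since $m\le\length M'+\sum_{P\in\Sigma'}m_P$, this proves~\eqref{eq-goal}.

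In general we argue by induction on $n$. Let $0\to V_1\to V\to V_2\to0$ be an exact sequence of representations, with $V_1,V_2\neq0$. The condition on $\xi$ is inherited by $V_1$ and $V_2$. The homology sequence of $U$ gives $m(V)\le m(V_1)+m(V_2)$. For $P\in\Sigma$ there is an exact sequence
$$H_2(U_P;\Vv_2)\to H_1(U_P;\Vv_1)\to H_1(U_P;\Vv)\to H_1(U_P;\Vv_2)\to0 .$$
Thus $H_1(U_P;\Vv_2)$ has finite length. The space $U_P$ has the homotopy type of a finite $2$-complex of Euler characteristic zero, so $H_2(U_P;\Vv_2)$ is free of rank zero. Hence $m_P(V)=m_P(V_1)+m_P(V_2)$, and~\eqref{eq-goal} for $V$ follows from the cases of $V_1$ and $V_2$.

Finally, \eqref{eq-goal} and the bounds on the $w_P$ give $m\le\sum_Pm_P$ and $m\le15\max_Pm_P$. These are the last two assertions.
\end{proof}

\subsection{Relation with the intersection form}

Let $X$ be the exterior of $\cC$ in a large ball. Like the affine surface $U$, it has the homotopy type of a $2$-complex. Let $\Vv_\Lambda^\vee$ and $\Delta^\vee$ be the local system and the polynomial of $(-\eps,\rho^*)$, where $\rho^*$ is the dual representation. There is an intersection pairing of free modules
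$$\varphi:H_2(X;\Vv_\Lambda)\times H_2(X;\Vv_\Lambda^\vee)\longrightarrow\Lambda .$$
If $\rho$ is unitary, then $\Delta^\vee=\overline\Delta$ and $\varphi$ is the form in~\eqref{eq-CF}. Put $s_\ell=\#(\cC_\ell\cap\Sing\cC)$ and $\alpha=\prod_\ell\alpha_\ell^{s_\ell-\chi(\cC_\ell)}$.

\begin{prop}\label{prop-CF}
Suppose that the Alexander modules of the affine singularity links and of the link at infinity are torsion. Then, for any $\rho$ and up to units of $\Lambda$,
$$\alpha\cdot\Delta_\infty\cdot\prod_{P\in\Sing\cC}\Delta_P=\Delta\cdot\Delta^\vee\cdot\det\varphi .$$
\end{prop}

\begin{proof}
We follow~\cite{CF}. For a space $Y$ with torsion homology, put $\tau(Y)=\prod_i\Delta^i(Y)^{(-1)^{i+1}}$. If the circle factor of $F\times S^1$ is a meridian of $\cC_\ell$, filtering by the cells of $F$ shows that the homology is torsion and that $\tau(F\times S^1)=\alpha_\ell^{-\chi(F)}$. The manifold $\partial X$ is glued along tori from the link exteriors and from products $F_\ell\times S^1$ with $\chi(F_\ell)=\chi(\cC_\ell)-s_\ell$. By Mayer--Vietoris, $\partial X$ has torsion homology and $\tau(\partial X)$ is the left-hand side.

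Write $H_j^\vee=H_j(X;\Vv_\Lambda^\vee)$, and use coefficients in $\Vv_\Lambda$ otherwise. Duality and universal coefficients give exact sequences
$$0\to\Ext^1_\Lambda(H_{j-1}^\vee,\Lambda)\to H_{4-j}(X,\partial X)\to\Hom_\Lambda(H_j^\vee,\Lambda)\to0,$$
and $H_i(X,\partial X)=0$ for $i\le1$. Since $H_2(X)$ is free, the sequence of the pair splits into $H_2(\partial X)\cong H_3(X,\partial X)$, $H_0(\partial X)\cong H_0(X)$, and
$$0\to H_2(X)\to H_2(X,\partial X)\to H_1(\partial X)\to H_1(X)\to0 .$$
So $H_1(X)$ and $H_1^\vee$ are torsion, and $H_2(\partial X)$ has the same order as $H_0^\vee$. The order of $H_1(\partial X)$ is $\det\varphi$ times the orders of $H_1(X)$ and $H_1^\vee$. Hence $\tau(\partial X)$ is also the right-hand side.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{The classical polynomial}

\begin{proof}[Proof of Corollary~\ref{cor-classical}]
Take $\cL_\infty$ generic, so that $\Delta_\cC=(t-1)\Delta$, and let $\xi\ne1$.

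(1) The Alexander module is a quotient of that of the link at infinity, and is killed by $t^d-1$; see~\cite{Li1}. So Proposition~\ref{prop-linear} applies to $A=M$. By Lemma~\ref{lem-local}, $a_P\le\nu-1$ for all $P$. Hence $m\le15(\nu-1)$.

(2) For $\xi=e^{\pi i/3}$ one has $m_P=1$ at cusps and $m_P=0$ at nodes. Theorem~\ref{thm-sharp} gives $d^2m/(m+1)\le3\kappa$.

Now let $B$ be the union of three general lines, let $\Gamma=B+\frac13\bar\cC$, and let $\delta$ be the number of nodes. One has $\chi(\bar\cC\setminus B)=-d^2+2\kappa+\delta$. The local orbifold Euler numbers are $\frac38$ at cusps and $\frac49$ at nodes. Therefore
$$e_{\rm orb}(\Pp^2,\Gamma)=\frac{d^2}3-\frac{23}{24}\kappa-\frac59\delta,\qquad(K+\Gamma)^2=\frac{d^2}9 .$$
As in~\cite[\S11]{La}, Theorem~\ref{thm-BMY} gives $\kappa\le\frac{64}{207}d^2$. Thus $\frac m{m+1}\le\frac{64}{69}$, that is, $m\le\frac{64}5<13$.
\end{proof}

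The first inequality in (2) is an equality for sextics with six cusps on a conic, with eight cusps and with nine cusps, for which $m=1$, $2$ and $3$. For $d=12$ and $m=4$ it requires $\kappa\ge39$, and the example of~\cite{CL} has degree $12$ and exactly $39$ cusps. That curve shows that the constants $15$ and $24$ in Theorem~\ref{thm-main} cannot be lowered below $4$ and $96/13$ respectively.

Let $F=0$ be an irreducible curve with only nodes and cusps, of degree divisible by $6$. By~\cite{CL}, the degree of $\Delta_\cC$ equals the Mordell--Weil rank of $u^2+v^3=F(x,y,1)$ over $\Cc(x,y)$. This rank is therefore at most $24$.

\subsection{Pencils}\label{sec-pencils}

Let $\bar\cC$ be the union of $k\ge3$ smooth members of a general pencil of degree $e$. Take $\cL_\infty$ generic and all $q_\ell=1$. Then $d=ke$, and there are $e^2$ ordinary $k$-fold points $P$, so that $\sum e_P=d^2$.

The pencil induces an epimorphism from $\pi_1(U)$ onto the fundamental group $\Pi$ of $\Pp^1$ minus $k$ points. Let $\rho$ come from a general $n$-dimensional representation of $\Pi$. It is irreducible and no $\rho(\gamma_\ell)$ has the eigenvalue $1$, so we may take $\xi=1$. Then $m\ge\dim H_1(\Pi;V)=n(k-2)$.

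The local group at a $k$-fold point is $\Zz\times\Pi$, and the generator of the center acts on $\Vv$ by $t^k$. Hence $m_P=n(k-2)$. The inequality of Theorem~\ref{thm-sharp} now reads $m\le n(k-2)$, so it is an equality for all $n$, $k$ and $e$.

\subsection{Line arrangements}

Let $\bar\cC$ consist of $d$ lines which are not concurrent. We claim that every root $\xi\ne1$ of $\Delta_\cC$ has multiplicity $m\le7$. A point of multiplicity $\nu_P$ has $e_P=\nu_P^2$ and $m_P\le\nu_P-2$. The sums below run over $\Sing\bar\cC$, so that $\sum\nu_P(\nu_P-1)=d(d-1)$.

Suppose that all $\nu_P\le2d/3$. Then $\sum\nu_P\ge d^2/3+d$ by~\cite[Proposition 11.3.1]{La}. For $\nu\ge2$, the inequality $\nu^2\frac{\nu-2}{\nu-1}\le\frac29\nu(5\nu-8)$ is equivalent to $(\nu-4)^2\ge0$. So Theorem~\ref{thm-sharp} gives
$$d^2\frac m{m+1}\le\frac29\Big(5d(d-1)-3\sum\nu_P\Big)<\frac89d^2,$$
and $m\le7$.

Suppose instead that one point has multiplicity $\nu_0=d-j>2j$, with $j\ge1$. Any other point with $\nu_P\ge3$ lies on $\nu'\ge\nu_P-1$ of the remaining $j$ lines, so that $\nu_P^2\le\frac92\nu'(\nu'-1)$. If $m>0$, Proposition~\ref{prop-key} applied with $a=1$ gives
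$$d^2\le\sum_{\nu_P\ge3}\nu_P^2\le\nu_0^2+\tfrac92j(j-1).$$
This contradicts $d^2-\nu_0^2=2\nu_0j+j^2>5j^2$. So $m=0$ in this case, and the claim is proved.

By~\cite{XYZ}, at most nine roots $\xi\ne1$ can occur. The degree of $\Delta_\cC$, which is the first Betti number of the Milnor fiber of the arrangement, is therefore at most $(d-1)+63=d+62$.

\end{document}
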